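\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\P{{\mathbb P}}
\def\F{{\mathbb F}}
\def\HH{{\mathbb H}}
\def\Cr{{\rm Cr}}
\def\Pic{{\rm Pic}}
\def\Aut{{\rm Aut}}
\def\GL{{\rm GL}}
\def\PGL{{\rm PGL}}
\def\End{{\rm End}}
\def\proof{{\bf Proof.}~}
\def\qed{{\hfill$\square$\medskip}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{A uniform Tits alternative and nonvanishing of algebraic entropy
for groups of birational transformations of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that there is an absolute constant $N$ such that any finite set of
birational maps of the plane in characteristic zero either generates a
virtually solvable group, or has two words of length at most $N$ which freely
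generate a free group. Over any field, a finitely generated subgroup of the
plane Cremona group is virtually nilpotent or has uniform exponential growth.
\end{abstract}

\section{Introduction}

Throughout, $S$ denotes a finite symmetric subset of a group, containing $1$,
and $S^n$ is the set of products of $n$ elements of $S$. If $S$ generates
$\Gamma$, put
\[
\omega(\Gamma,S)=\lim_{n\to\infty}|S^n|^{1/n},\qquad
\omega(\Gamma)=\inf_S\omega(\Gamma,S).
\]
The number $\ln\omega(\Gamma)$ is the {\sf algebraic entropy} of $\Gamma$, and
{\sf uniform exponential growth} means that it is positive. Call two elements a
{\sf free pair} if they freely generate a free group. Following Alperin and
Noskov \cite{AN}, we say that $\Gamma$ has the {\sf UFG-property} if there is
an $N$ such that $S^N$ contains a free pair for every generating set $S$. Then
$\omega(\Gamma)\ge 3^{1/N}$.

In \cite{AN} this property is proved for nonelementary geometrically finite
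groups of isometries of pinched Hadamard manifolds, with $N$ depending on the
group. We consider the {\sf Cremona group} $\Cr(k)$ of all birational
transformations of $\P^2$ over a field $k$. It acts by isometries on an
infinite dimensional Hadamard manifold of curvature $-1$, but the action is far
from proper, and $\Cr({\mathbb C})$ is not linear \cite{Co}. Cantat \cite{Ca}
used this action to prove that a finitely generated subgroup of
$\Cr({\mathbb C})$ is virtually solvable or contains a free pair. We show that
the length of the pair can be bounded, independently of the generators, the
subgroup and the field.

\begin{theorem}\label{main}
There is an absolute constant $N$ with the following property. If $k$ is a
field of characteristic zero and $S\subset\Cr(k)$ generates a group which is
not virtually solvable, then $S^N$ contains a free pair.

The same holds for birational transformations of any irreducible projective
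surface over an algebraically closed field of characteristic zero, with $N$
depending only on the surface.
\end{theorem}

Thus all these subgroups of $\Cr(k)$ have the UFG-property and entropy at least
$(\ln3)/N$. The central step holds in all characteristics. It concerns the
{\sf dynamical degree} $\lambda(g)=\lim(\deg g^n)^{1/n}$.

\begin{theorem}\label{dyn}
There is an absolute constant $N_1$ such that, for any field $k$ and any
$S\subset\Cr(k)$, if $\lambda(g)=1$ for all $g\in S^{N_1}$, then $\lambda(g)=1$
for all $g\in\langle S\rangle$.
\end{theorem}

Theorem \ref{main} is false in every positive characteristic (Example
\ref{charp}). Nonvanishing of entropy nevertheless persists.

\begin{theorem}\label{ueg}
Over any field $k$, a finitely generated subgroup $\Gamma$ of $\Cr(k)$ is
virtually nilpotent or has uniform exponential growth. If $\Gamma$ is not
virtually solvable and preserves no pencil of rational curves over
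$\overline k$, then its entropy exceeds an absolute positive constant.
\end{theorem}

The plan of the proof is that of \cite{AN}: use a neutered space to find a
short hyperbolic isometry, separate its axis from a conjugate axis, and play
ping-pong. The Cremona group acts coboundedly on its neutered space. This is
close to Lonjou's description of the Voronoi cells of the action \cite{Lo} and
to the reduction of degrees in \cite{BC}; we give a direct proof by the
classical method of Noether and Castelnuovo. What has to be replaced is
properness. We show that a group has bounded degree as soon as a ball of
definite radius has (Lemma \ref{chain}). To separate axes we combine this with
Serre's Jordan-type theorem and the Cayley--Hamilton theorem. The stabilizers
of cusps are not virtually nilpotent and need a separate argument.

Let us recall what was known. Uniform exponential growth holds for
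nonelementary hyperbolic groups \cite{Ko}. It also holds, apart from virtually
nilpotent groups, for finitely generated discrete groups in pinched negative
curvature \cite{BCG}, linear groups in characteristic zero \cite{EMO} and
subgroups of mapping class groups \cite{Ma}. A good action on a hyperbolic
space is not enough by itself: Sauer and Schesler \cite{SS} have found an
acylindrically hyperbolic group of zero entropy. For birational maps, the Tits
alternative without bounds is due to Lamy \cite{La} (polynomial automorphisms),
Cantat \cite{Ca} and Urech \cite{Ur} (arbitrary subgroups). Xie \cite{Xi} gave
a finite test for $\lambda(g)>1$ for a single map of given degree. Lonjou,
Przytycki and Urech \cite{LPU} proved that a finitely generated group has
bounded degree if all its cyclic subgroups have. To our knowledge the three
theorems above are new even with constants depending on the group.

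Theorem \ref{main} is the Cremona analogue of the following result of
Breuillard, which we use for the linear groups that occur.

\begin{theorem}\label{linear}{\rm\cite{Br1,Br2}}
For each $d$ there is $N(d)$ such that, if $K$ is any field and
$S\subset\GL_d(K)$ generates a group which is not virtually solvable, then
$S^{N(d)}$ contains a free pair.
\end{theorem}

We make no claim of an absolute entropy bound for solvable subgroups of
exponential growth. Already for linear groups this would imply Lehmer's
conjecture, see \cite{Br2}.

\section{Miscellany about the Picard--Manin space}

From now on $k$ is algebraically closed, which loses no generality, and
$\Cr=\Cr(k)$. We recall the standard construction, see \cite{Ca,BC}.

A {\sf model} is a smooth projective surface with a birational map to $\P^2$.
Let ${\cal Z}$ be the direct limit of the Picard groups of all models under
pull-back by birational morphisms. It carries the integer valued intersection
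form. For each model $Y$ there is an orthogonal decomposition
\[
{\cal Z}=\Pic(Y)\oplus\bigoplus_p\Z e_p,\qquad e_p^2=-1,
\]
where $p$ runs over the points of $Y$, including infinitely near ones, and
$e_p$ is the class of the exceptional divisor of $p$. The formula
$\kappa(c)=-K_Y\cdot c$ for $c\in\Pic(Y)$ defines a linear form on $\cal Z$,
with $\kappa(e_p)=1$ and $\kappa(\ell)=3$ for the class $\ell$ of a line.
The group $\Cr$ acts on $\cal Z$ preserving both forms.

Complete ${\cal Z}\otimes\R$ by allowing square summable coefficients. In the
completion,
\[
\HH=\{x:\ x^2=1,\ x\cdot\ell>0\},\qquad \cosh d(x,y)=x\cdot y,
\]
is a real hyperbolic space of infinite dimension, and $\deg g=\ell\cdot g\ell$.
The translation length of $g$ is $\|g\|=\ln\lambda(g)$. If it is positive, $g$
is {\sf hyperbolic}. Then $g$ preserves a unique geodesic line, its {\sf axis},
and fixes no nonzero vector $u$ with $u^2\ge0$. Geodesics are parameterized by
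arc length.

\begin{lemma}\label{proj}
Let $\pi$ be the nearest point projection to a geodesic line $A$ in $\HH$, and
let $y,z\in\HH$.

1) If $d(\pi y,\pi z)>2$, then $d(y,z)>d(y,A)$.

2) If $\pi y=A(-T)$ and $\pi z=A(T)$ with $T>0$, then there are points $y_t$,
$|t|\le T$, running monotonically along $[y,z]$, with
$\tanh d(y_t,A(t))\le\cosh t/\cosh T$.
\end{lemma}

\proof Write $y=(\cosh r)(\pi y+v)$, where $r=d(y,A)$ and $v$ is orthogonal to
the plane of $A$, of norm $\sqrt{-v^2}=\tanh r<1$. Write
$z=(\cosh r')(\pi z+v')$ in the same way. In case 1) we get
$y\cdot z>\cosh r\cosh r'(\cosh2-1)>\cosh r$.

In case 2), $A(t)=\alpha A(-T)+\beta A(T)$ with $\alpha=\sinh(T-t)/\sinh2T$ and
$\beta=\sinh(T+t)/\sinh2T$. The vector $A(t)+\alpha v+\beta v'$ is a
nonnegative combination of $y$ and $z$, so it is proportional to a point $y_t$
of $[y,z]$. The norm of $\alpha v+\beta v'$ is at most
$\alpha+\beta=\cosh t/\cosh T$. \qed

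Let $Z_0\subset\HH$ consist of the points which are finite nonnegative
combinations of the classes $g\ell$, $g\in\Cr$, and let $Z$ be its closure.
This set is convex and invariant. It contains the axis of each hyperbolic $g$,
by Lemma \ref{proj} applied to the segments $[g^{-n}\ell,g^n\ell]$. Since $Z$
is a geodesic $\delta$-hyperbolic space with absolute $\delta$, we have the
following.

\begin{lemma}\label{bf}{\rm(\cite{BF}, Theorem 1.4 and Proposition 11.1;
compare \cite{Ko,AN})}
There are absolute constants $\tau_0\ge1$ and $C_0$ with these properties.

1) If $S\subset\Cr$ and $\|g\|<\tau_0$ for all $g\in S^2$, then some $x\in Z$
satisfies $d(x,sx)\le C_0$ for all $s\in S$.

2) If $\|g\|,\|h\|\ge\tau_0$ and the axes of $g,h$ are different, then one of
the four pairs $g^{\pm1},h^{\pm1}$ freely generates a free semigroup.
\end{lemma}

We write $\F_n$ for the Hirzebruch surface with a section of self-intersection
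$-n$.

\begin{definition}{\rm
A {\sf cusp} is a class $u\in\cal Z$ of one of two types:

(I) the class of a fibre of a ruling of a model isomorphic to some $\F_n$;

(II) the class $-K_X$ of a model $X$ with $K_X^2=0$.}
\end{definition}

Cusps are isotropic. They are effective (in type II by Riemann--Roch), so they
are positive on $\HH$. They are primitive, since they have intersection number
$1$ with a section or with a $(-1)$-curve.

\begin{lemma}\label{horo}
For $x,y\in\HH$ and distinct cusps $u,u'$ we have
\[
y\cdot u\le e^{d(x,y)}\,x\cdot u,\qquad (x\cdot u)(x\cdot u')\ge 1/2.
\]
In particular the open horoballs $O_u=\{x:\ x\cdot u<1/2\}$ are disjoint.
\end{lemma}

\proof Write $u=(x\cdot u)(x+v)$ with $v\cdot x=0$ and $v^2=-1$. As
$|y\cdot v|\le\sinh d(x,y)$, the first inequality follows. Writing $u'$ in the
same way gives $u\cdot u'\le2(x\cdot u)(x\cdot u')$. Finally $u\cdot u'$ is a
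positive integer, because $u$ and $u'$ are not proportional. \qed

\section{Elementary groups of birational maps}

Let $\Cr_D$ be the set of maps of degree at most $D$, and let $V_D$ be the
vector space of triples of ternary forms of degree $D$. A subgroup is
{\sf bounded} if it lies in some $\Cr_D$, that is, if it has bounded orbits in
$\HH$. We collect the known facts that we need.

\begin{theorem}\label{known}
1) {\rm\cite{BlF}} Left and right translations are homeomorphisms for the
Zariski topology of $\Cr$. The closure of a subgroup contained in $\Cr_D$ is
again a subgroup contained in $\Cr_D$. With its induced topology it is a linear
algebraic group, of dimension at most $\dim V_D$.

2) {\rm(Regularization and equivariant minimal models, see \cite{Is,Bl,SZ})}
A bounded subgroup acts by automorphisms on some model $X$, with finite image
in $\GL(\Pic X)$, where $X$ is a del Pezzo surface or has an invariant conic
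bundle structure.

3) {\rm(\cite{Se}, Theorem 5.3)} There is an absolute constant $J$ such that,
in characteristic zero, every finite subgroup of $\Cr$ has a normal abelian
subgroup of rank at most $2$ and index at most $J$.

4) {\rm(\cite{BS}, Lemme 5.11)} In characteristic zero a linear algebraic
group has a finite subgroup which meets every connected component.
\end{theorem}

For a smooth projective curve $C$ let
\[
{\cal J}_C=\PGL_2(k(C))\rtimes\Aut(C)
\]
be the group of birational maps of $C\times\P^1$ which permute the fibres over
$C$. The {\sf Jonqui\`eres group} is ${\cal J}={\cal J}_{\P^1}\subset\Cr$. A
subgroup of $\Cr$ which preserves a ruling or a conic bundle structure is
conjugate into $\cal J$. We shall use freely that virtually solvable groups are
closed under extensions.

\begin{lemma}\label{solv}
If a model $Y$ has Picard rank at least $3$, then the automorphisms of $Y$
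acting trivially on $\Pic(Y)$ form a solvable group.
\end{lemma}

\proof There is a birational morphism $Y\to\F_n$ which is not an isomorphism.
The group preserves each irreducible curve of negative self-intersection. So it
descends to $\F_n$, where it preserves the ruling and fixes a point. Its action
on the base has a fixed point, hence solvable image. If $n\ge1$, the kernel of
this action acts faithfully on the generic fibre and fixes the point given by
the negative section. If $n=0$, the kernel is a subgroup of $\PGL_2(k)$ with a
fixed point in $\P^1$. In both cases it is solvable. \qed

\begin{lemma}\label{cuspstab}
The stabilizer of a cusp of type I is conjugate into $\cal J$. The stabilizer
of a cusp of type II is virtually solvable.
\end{lemma}

\proof If $g$ fixes the fibre class of a ruling, then on a common resolution
the fibres of the ruling and of its image have intersection number zero. So the
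two fibrations coincide.

Let $g$ fix $-K_X$, where $K_X^2=0$. Take birational morphisms
$\phi,\phi':Y\to X$ with $\phi'=g\phi$. Then $\phi^*K_X=\phi'^*K_X$ in
$\Pic(Y)$, so the ramification divisors of $\phi$ and $\phi'$ are linearly
equivalent. An effective exceptional divisor is alone in its linear system, so
they are equal. Thus $\phi$ and $\phi'$ contract the same curves and
$g\in\Aut(X)$. The image of $\Aut(X)$ in the orthogonal group of
$\Pic(X)\cong\Z^{1,9}$ fixes the isotropic vector $K_X$. It therefore acts
properly on a horosphere of the hyperbolic $9$-space and is virtually abelian,
by Bieberbach's theorem. The kernel is solvable by Lemma \ref{solv}. \qed

\begin{lemma}\label{axisstab}
If $\Gamma\le\Cr$ contains a hyperbolic element $g$ and preserves its axis,
then $\Gamma$ is virtually solvable.
\end{lemma}

\proof The subgroup $\Lambda$ fixing the axis pointwise is normal and bounded,
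with solvable quotient. Let it act on $X$ as in Theorem \ref{known}, 2). As $g$
normalizes $\Lambda$, the base points of $g:X\dashrightarrow X$, including the
infinitely near ones, are permuted by $\Lambda$. Hence $\Lambda$ acts on their
blow-up $Y$, and a subgroup of finite index acts trivially on $\Pic(Y)$. If $Y$
has Picard rank at least $3$, Lemma \ref{solv} finishes the proof. Otherwise
$Y=X$, or $X=\P^2$ and $Y=\F_1$. In either case $g$ is an automorphism of $X$
and $K_X^2\ge8$. Then $g$ fixes $K_X$, which is impossible. \qed

\section{Geometric finiteness of the Cremona group}

The {\sf neutered space} is what remains of $Z$ after removing a horoball at
each cusp. It lies in a bounded neighbourhood of one orbit.

\begin{theorem}\label{gf}
For each $\varepsilon>0$ there is $R(\varepsilon)$, independent of $k$, such
that any $x\in Z$ with $x\cdot u\ge\varepsilon$ for all cusps $u$ lies within
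distance $R(\varepsilon)$ of the orbit $\Cr\,\ell$.
\end{theorem}

\proof By Lemma \ref{horo} it suffices to treat $x\in Z_0$. Then $\kappa(x)>0$,
and $x$ has nonnegative intersection with every effective class. On any model,
the multiplicities $m_p=x\cdot e_p$ are therefore nonnegative, and $m_q\le m_p$
when $q$ is infinitely near to $p$. Only finitely many are nonzero.

Step 1): {\it There is a model $Y$, isomorphic to $\P^2$ or to some $\F_n$,
such that}
\begin{equation}\label{reduced}
x=-tK_Y+cf-\sum m_pe_p,\qquad t>0,\quad c\ge0,\quad 0\le m_p\le t .
\end{equation}
Here $f$ is the fibre class of $\F_n$, and $c=0$ if $Y=\P^2$.

The products of $x$ with cusps are nonnegative integer combinations of finitely
many positive numbers. So there is a cusp $f$ of type I minimizing $x\cdot f$
among such cusps. Put $2t=x\cdot f$. On a corresponding model $Y=\F_n$ the
class $x$ has the form (\ref{reduced}), apart from the conditions $c\ge0$ and
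$m_p\le t$.

If some $m_p>t$, we can take $p$ to be a proper point of $Y$. Blow it up and
contract the fibre through it. This keeps $f$, and replaces $e_p$ by $f-e_p$,
which has multiplicity $2t-m_p<t$. The other exceptional classes are unchanged.
After finitely many steps all $m_p\le t$.

Let $\sigma$ be a section with $\sigma^2=-n$. Then
\begin{equation}\label{section}
0\le x\cdot\sigma=(2-n)t+c .
\end{equation}
Suppose that $c<0$, so that $n\le1$. If $n=0$, then $\sigma$ is a cusp of type
I with $x\cdot\sigma<2t$, against the choice of $f$. So $n=1$. Contract
$\sigma$ to get a plane with line class $\ell'=\sigma+f$, and put
$a=x\cdot\ell'=3t+c<3t$. For each proper point $p$ of this plane, $\ell'-e_p$
is a cusp of type I. Hence $a-m_p\ge2t>2a/3$. So all multiplicities are less
than $a/3$, and (\ref{reduced}) holds on this plane with $a/3$ in place of $t$.

Step 2): {\it $t\le\max(2,3/\varepsilon)$.} From (\ref{reduced}),
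\[
1=x^2=t^2K_Y^2+4tc-\sum m_p^2,\qquad \kappa(x)=tK_Y^2+2c-\sum m_p .
\]
Consequently
\begin{equation}\label{noether}
1=t\,\kappa(x)+2tc+\sum m_p(t-m_p).
\end{equation}
All terms are nonnegative, so
\[
0<\kappa(x)\le\frac1t,\qquad 0\le 2c\le\frac1t,\qquad
\sum\min(m_p,t-m_p)\le\frac2t .
\]
Suppose that $t\ge2$ and let $I=\{p:\ m_p>t/2\}$. Then
\[
t\,\bigl|K_Y^2-|I|\bigr|\le|\kappa(x)-2c|+\Bigl|\sum m_p-t|I|\Bigr|
\le\frac3t<t ,
\]
so $|I|=K_Y^2$. If $q\in I$ is infinitely near to $p$, then $p\in I$. We can
thus blow up $I$, and we obtain a model $X$ with $K_X^2=0$. For the cusp
$u=-K_X=-K_Y-\sum_{p\in I}e_p$ we find
\[
\varepsilon\le x\cdot u=\kappa(x)+\sum_{p\notin I}m_p\le\frac3t .
\]

Step 3): {\it Conclusion.} The line class $\ell'$ of any model isomorphic to
$\P^2$ lies in $\Cr\,\ell$. If $Y=\P^2$, then $x\cdot\ell'=3t$ and we are done.
If $Y=\F_n$, then $2t=x\cdot f\ge\varepsilon$. The class $\sigma+(n+1)f$ embeds
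$Y$ as a scroll of degree $n+2$ in $\P^{n+3}$. Projection from $n+1$ general
points $q$ of the scroll is birational onto a plane, with line class
$\ell'=\sigma+(n+1)f-\sum e_q$. By (\ref{section}),
\[
x\cdot\ell'\le(n+4)t+c\le6t+2c\le6t+1/t ,
\]
and this is bounded in terms of $\varepsilon$. \qed

\section{Uniform hyperbolic elements in groups of birational maps}

The next lemma takes the place of properness. Its proof is a stabilization
argument in the spirit of the escape lemma of \cite{EMO}. For iterates of a
single map compare \cite{CX}.

\begin{lemma}\label{chain}{\sf(A bounded ball gives a bounded group)}
For each integer $D$ there is $n(D)$, independent of $k$ and of $|S|$, such
that $S^{n(D)}\subset\Cr_D$ implies $\langle S\rangle\subset\Cr_D$.
\end{lemma}

\proof A birational map lies in $\Cr_D$ exactly when it is represented by a
nonzero triple in $V_D$, common factors being allowed. Let $G,H\in V_D$
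represent $g,h\in\Cr_D$. The triple $H\circ G$ is nonzero and represents $hg$.
So $hg\in\Cr_D$ if and only if the linear map
\[
F\longmapsto F\times(H\circ G),\qquad F\in V_D,
\]
given by the cross product is not injective. This means that its minors of
order $\dim V_D$ vanish. For fixed $H$ they are forms of degree $D\dim V_D$ in
the coefficients of $G$. Let $W$ be the space of all forms of that degree on
$V_D$, and put $n=n(D)=\dim W+1$.

For $0\le j\le n$ let $W_j\subset W$ be spanned by these minors, for all
$H\in V_D$ representing elements of $S^j$. Since $S^j\subset\Cr_D$, the set
\[
Y_j=\{g\in\Cr_D:\ S^jg\subset\Cr_D\}
\]
consists of those $g\in\Cr_D$ whose representatives are zeros of $W_j$. The
spaces $W_j$ increase, so $W_j=W_{j+1}$ for some $j<n$. Then
$SY_j=SY_{j+1}\subset Y_j$. As $1\in Y_j$, we get
$\langle S\rangle\subset Y_j\subset\Cr_D$. \qed

\begin{theorem}\label{short}
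There is an absolute constant $N_1$ such that for every $S\subset\Cr$ one of
the following holds:

1) $S^{N_1}$ contains an element $g$ with $\|g\|\ge\tau_0$;

2) $\langle S\rangle$ fixes a cusp;

3) $\langle S\rangle$ is bounded.
\end{theorem}

\proof Fix $\varepsilon>0$ with $\varepsilon^2e^{C_0}<1/2$ and an integer
$D\ge\cosh(2R(\varepsilon)+C_0)$. Put $n=n(D)$ and $N_1=2n$. If 1) fails, Lemma
\ref{bf} gives a point $x\in Z$ moved at most $C_0$ by every element of $S^n$.

Suppose that $x\cdot u<\varepsilon$ for a cusp $u$. For $s\in S$ we have
$x\cdot su=s^{-1}x\cdot u\le e^{C_0}\varepsilon$. So
$(x\cdot u)(x\cdot su)<1/2$, and $su=u$ by Lemma \ref{horo}.

If there is no such cusp, then by Theorem \ref{gf} we may conjugate so that
$d(x,\ell)\le R(\varepsilon)$. Now $S^n\subset\Cr_D$, and Lemma \ref{chain}
gives 3). \qed

In cases 2) and 3) the group has no hyperbolic element. This proves Theorem
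\ref{dyn}.

\section{Separation of axes}

In this section the characteristic is zero. For elements $g,w$ of a group we
write
\[
w_i=g^iwg^{-i},\qquad F_j=\langle w_0,\ldots,w_j\rangle ,
\]
so that $gF_jg^{-1}\subset F_{j+1}$.

\begin{lemma}\label{finite}
There is $m_0=m_0(J)\ge1$ with the following property. Suppose that $F_{m_0}$
is finite and has a normal abelian subgroup $P$ of rank at most $2$ and index
at most $J$. Then all the $w_i$, $i\in\Z$, generate a finite group.
\end{lemma}

\proof Put $r=J!$, choose $l$ with $2^l>Jr^2$, and let $m_0=l+2$. Let $A_0$ be
generated by the $r$-th powers of the elements of $F_l$. It is normal in $F_l$.
It contains the $r$-th powers of $F_l\cap P$, so its index is at most $Jr^2$.

The groups $A_i=g^iA_0g^{-i}$, $i=0,1,2$, are generated by $r$-th powers of
elements of $F_{m_0}$, and so they lie in $P$. They have the same exponent $q$.
Hence $A_0A_1A_2$ embeds in $(\Z/q)^2$, which is an injective $\Z/q$-module.
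The homomorphism $A_0A_1\to A_1A_2$ given by conjugation by $g$ therefore
extends to an endomorphism of $(\Z/q)^2$. By the Cayley--Hamilton theorem,
$A_2\subset A_0A_1$. Thus $g$ normalizes the finite group $B=A_0A_1$.

The element $w_1$ lies in both $F_l$ and $gF_lg^{-1}$, so it normalizes $A_0$
and $A_1$. Hence $B$ is normal in $\langle g,w_1\rangle=\langle g,w\rangle$.
Modulo $B$, the group $F_l$ has order less than $2^l$. So $F_jB=F_{j+1}B$ for
some $j<l$. This finite group contains $w$ and is normalized by $g$. \qed

\begin{theorem}\label{sep}{\sf(Separation of axes)}
There is an absolute integer $M$ with the following property. Let $g,h\in\Cr$
have the same translation length $\tau\ge1$ and different axes $A,A'$. Then the
projection of $A'$ to $A$ has length at most $M\tau$.
\end{theorem}

\proof Put $R=R(1/2)$, and fix an integer $D\ge\cosh(2R+1)$. Let
\[
m=(\dim V_D+1)\,m_0,\qquad \eta=\frac1{4n(D)} .
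\]
Choose $M\ge4m+4$ with $2e^{-M/4}\le\tanh\eta$. Suppose that the projection is
longer than $M\tau$. We may assume that it contains $A([-T,T])$, where
$T=M\tau/2$.

Step 1): {\it A bounded group.} By Lemma \ref{proj}, for $|t|\le T/2$ the point
$A(t)$ is within $\eta$ of a point $y_t$, which runs monotonically along $A'$.
Replacing $h$ by its inverse if necessary, we may assume that $h$ translates in
that direction. For $|t|\le m\tau$ the distance $d(y_t,y_{t+\tau})$ differs
from $\tau$ by at most $2\eta$, so $d(hy_t,y_{t+\tau})\le2\eta$. Therefore
$w=g^{-1}h$ satisfies
\begin{equation}\label{small}
d(wA(t),A(t))\le4\eta,\qquad |t|\le m\tau .
\end{equation}

If the segment $A([0,\tau])$ were covered by the disjoint open horoballs $O_u$,
it would lie in one of them. Then $O_u$ would meet $O_{gu}$, giving $gu=u$,
which is impossible. So by Theorem \ref{gf} we may conjugate to have
$d(x,\ell)\le R$ for some $x\in A([0,\tau])$. By (\ref{small}), each of
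$w_0,\ldots,w_m$ moves $x$ by at most $4\eta$. A word of length at most $n(D)$
in these elements and their inverses moves $x$ by at most $1$, and so lies in
$\Cr_D$. Lemma \ref{chain} gives $F_m\subset\Cr_D$.

Step 2): {\it A bounded group normalized by $g$.} For $j\le m$ let $G_j$ be the
identity component of the Zariski closure of $F_j$. These groups increase and
have dimension at most $\dim V_D$. So for some $j\le m-m_0$ we have
$G_j=G_{j+1}=\cdots=G_{j+m_0}$. Call this group $G$. It is normalized by $w$.
Moreover $gGg^{-1}\subset G_{j+1}=G$, and equality holds by dimension.

Consider the quotient by $G$ of the normalizer of $G$ in $\Cr$. The image of
$F_{m_0}$ in it is a subgroup of the group of components of the closure of
$F_{j+m_0}$. By Theorem \ref{known}, 4), it is a subquotient of a finite
subgroup of $\Cr$. By part 3) of that theorem it satisfies the hypothesis of
Lemma \ref{finite}. So the images of all the $w_i$, $i\in\Z$, generate a finite
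group. Hence the $w_i$ lie in finitely many cosets of $G$, and their degrees
are bounded.

It follows that $d(wg^{-i}x,g^{-i}x)=d(w_ix,x)$ is bounded for $i\in\Z$. So
$wA=A$, and $h=gw$ preserves $A$. This contradicts $A\ne A'$. \qed

\section{Groups preserving a ruling}

Let $\Gamma=\langle S\rangle\le{\cal J}_C$. Put $K=k(C)$ and
$\Lambda=\Gamma\cap\PGL_2(K)$, and let $B=\Gamma/\Lambda\le\Aut(C)$. Let $\rho$
be a representation of the algebraic group $\PGL_2$ on $V=K^v$, defined over
the prime field. Then $\Gamma$ acts on $\End_K(V)$ by semilinear ring
automorphisms, with $\gamma$ taking $\rho(a)$ to $\rho(\gamma a\gamma^{-1})$.
We shall also use that a subgroup of index $i$ in $\Gamma$ is generated by its
intersection with $S^{2i-1}$ \cite{SW}.

\begin{lemma}\label{kernel}
Suppose that $\Lambda$ is not virtually solvable and that $S^c\cap\Lambda$
contains an element $a\ne1$. Then $S^{N'}$ contains a free pair. In
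characteristic zero $N'$ depends only on $c$. In positive characteristic, for
$C=\P^1$, it depends only on $c$ and $\Gamma$.
\end{lemma}

\proof A virtually solvable subgroup of $\PGL_2(K)$ is finite or preserves a
set of one or two points of $\P^1(\overline K)$. Those which preserve no such
set have order at most $60$ in characteristic zero. In positive characteristic
Dickson's classification adds the conjugates of ${\rm PSL}_2(q)$ and
$\PGL_2(q)$. For subgroups of $\Lambda$ the number $q$ is bounded in terms of
$\Gamma$. Indeed, the values of ${\rm tr}^2/\det$ on $\Lambda$ lie in a
finitely generated field, and only finitely many elements of this field are
algebraic over the prime field.

Choose $\rho$ absolutely irreducible, with $v\ge3$ and with $v^2$ larger than
all these orders. In characteristic zero we take the eighth symmetric power.
A group preserving one or two points of $\P^1(\overline K)$ has an invariant
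subspace of dimension one or two in $\overline K^v$. So the image of a
virtually solvable subgroup of $\Lambda$ never spans $\End_K(V)$.

Let $\Lambda_j$ be generated by the conjugates of $a$ under $S^j$, and let
$L_j$ be the $K$-span of $\rho(\Lambda_j)$. For some $j<v^2$ we have
$L_j=L_{j+1}$. Then $L_j$ is $\Gamma$-invariant, so it contains the image of
the normal closure of $a$ in $\Lambda$. Now $\Lambda$ is Zariski dense in the
simple group $\PGL_2$, hence so is this normal closure. By Burnside's theorem
$L_j=\End_K(V)$. Thus $\Lambda_j$ is not virtually solvable. It is generated by
a subset of $S^{c+2v^2}$ and embeds in $\GL_3(K)$, so Theorem \ref{linear}
applies. \qed

The group $B$ need not be finitely presented, so a short element of $\Lambda$
is not automatically available. This is the difficulty in the next proof.

\begin{theorem}\label{jonq}
In characteristic zero there is an absolute constant $N_2$ such that, if
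$\Gamma=\langle S\rangle\le\cal J$ is not virtually solvable, then $S^{N_2}$
contains a free pair.
\end{theorem}

\proof A pair with free image in a quotient is free. So if $B\le\PGL_2(k)$ is
not virtually solvable, Theorem \ref{linear} applies. Assume that $B$ is
virtually solvable; then $\Lambda$ is not. After passing to a subgroup of index
at most $60$, we may assume that $B$ consists of affine maps of the line. By
Lemma \ref{kernel} we may also assume that $S^{96}\cap\Lambda=\{1\}$.

Choose a nontrivial commutator $b$ of two elements of $S$. It acts on the base
as a nontrivial translation. Let $E_j$ be generated by the conjugates of $b$
under $S^j$. The commutators of the generators of $E_{10}$ lie in
$S^{96}\cap\Lambda$, so $E_{10}$ is abelian.

Let $\rho$ be the adjoint representation, so that $v=3$. Let $U_j$ be the set
of elements of $\End_K(V)$ fixed by $E_j$. In characteristic zero, a rational
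function invariant under a nontrivial translation is constant. Fixed vectors of
a semilinear map which are independent over the fixed field are independent
over $K$. Hence the $U_j$ are $k$-vector spaces of dimension at most $9$. They
decrease, so $U_j=U_{j+1}$ for some $j\le9$. Since
$E_j\subset sE_{j+1}s^{-1}$ for $s\in S$, the space $U_j$ is
$\Gamma$-invariant. The action of $\Gamma$ on it is $k$-linear. Let $Q$ be the
centralizer of $E_j$ in $\Gamma$.

Case 1): {\it $Q\cap\Lambda$ contains an element $a\ne1$.} Then
$\rho(a)\in U_j$. The kernel of the action of $\Lambda$ on $U_j$ centralizes
$a$, so it is virtually solvable. Therefore the image of $\Gamma$ in $\GL(U_j)$
is not virtually solvable, and Theorem \ref{linear} applies.

Case 2): {\it $Q\cap\Lambda=\{1\}$.} Then $Q$ embeds in the centralizer of a
nontrivial translation in the affine group, so $Q$ is abelian. It contains
$E_{j+1}$, and hence centralizes $E_{j+1}$. So $sQs^{-1}$ centralizes $E_j$ for
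every $s\in S$, which means that $Q$ is normal. Two normal subgroups with
trivial intersection commute. Thus $\Lambda$ centralizes $E_j\subset Q$, that
is, $\Lambda\subset Q$. This gives $\Lambda=\{1\}$, a contradiction. \qed

\section{Free subgroups}

\begin{lemma}\label{pingpong}
In characteristic zero, if $g,h\in\Cr$ have the same translation length
$\tau\ge1$ and different axes, then $g^{M+5},h^{M+5}$ is a free pair.
\end{lemma}

\proof Let $\pi,\pi'$ be the projections to the axes $A,A'$. By Theorem
\ref{sep} the intervals $I=\pi(A')$ and $I'=\pi'(A)$ have length at most
$M\tau$. Consider the nonempty sets
\[
\Omega=\{y:\ d(\pi y,I)>2\},\qquad \Omega'=\{y:\ d(\pi'y,I')>2\}.
\]
By Lemma \ref{proj}, points of $\Omega$ are strictly closer to $A$ than to
$A'$, and the reverse holds on $\Omega'$. So the two sets are disjoint. For
$|i|\ge M+5$ the element $g^i$ maps the complement of $\Omega$ into $\Omega$,
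and $h^i$ maps the complement of $\Omega'$ into $\Omega'$. The ping-pong lemma
applies. \qed

The restriction on the characteristic cannot be dropped. The next example
imitates the familiar approximation of lamplighter groups by groups acting on
trees.

\begin{example}\label{charp}
Let $k$ have characteristic $p>0$ and contain an element $\alpha$
transcendental over the prime field. For every $n\ge1$ there is $S\subset\Cr$
such that $\langle S\rangle$ contains a free pair but $S^n$ does not.
\end{example}

\proof Let $E$ be the finite additive group generated by the $\alpha^i$,
$|i|\le n$. The polynomial $P(x)=\prod_{e\in E}(x-e)$ is additive. Put
\[
b(x,y)=(x,\alpha y+P(x)^{p+1}),\qquad g(x,y)=b(y,x),\qquad w(x,y)=(x+1,y),
\]
and $S=\{1,g^{\pm1},w^{\pm1}\}$. Conjugation by $b^{\pm1}$ takes the
translation by $(e,e')$ to the translation by $(e,\alpha^{\pm1}e')$ if
$e\in E$, and to a map which is not affine if $e\notin E$. Hence $g^iwg^{-i}$
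is a translation for $|i|\le2n$, and it is not affine for some $i>0$ and for
some $i<0$. The commutator of any two elements of $S^n$ is then a translation,
of order dividing $p$. So $S^n$ contains no free pair.

By the Jung--van der Kulk theorem, the polynomial automorphisms of the plane
form the amalgam of the affine and the triangular groups. On the Bass--Serre
tree $g$ is hyperbolic, and its axis contains the base edge. The element $w$
fixes this edge and, by the above, fixes only a bounded part of the axis. So
the axes of $g$ and $wgw^{-1}$ have bounded intersection, and high powers of
these two elements form a free pair. \qed

{\bf Proof of Theorem \ref{main}.}
Let $\Gamma=\langle S\rangle\le\Cr$ be not virtually solvable, and apply
Theorem \ref{short}. In case 1) we have $g\in S^{N_1}$ with $\|g\|\ge\tau_0$.
By Lemma \ref{axisstab} some $s\in S$ does not preserve the axis of $g$. Lemma
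\ref{pingpong}, applied to $g$ and $sgs^{-1}$, gives a free pair of length at
most $(M+5)N_1+2$.

In cases 2) and 3), Lemma \ref{cuspstab} and Theorem \ref{known} show that
$\Gamma$ is conjugate into $\cal J$ or acts by automorphisms on a del Pezzo
surface $X$. The first possibility is covered by Theorem \ref{jonq}. In the
second, $\Gamma$ acts faithfully and linearly on $H^0(X,-3K_X)$, which has
dimension at most $55$. Theorem \ref{linear} applies.

It remains to consider irrational surfaces. If the surface is birational to
$C\times\P^1$, with $C$ of positive genus, its group of birational maps is
${\cal J}_C$, and $\Aut(C)$ is virtually abelian. Pass to a subgroup of
$\Gamma$, of index bounded in terms of $C$, for which $B$ is abelian. Some
commutator of two generators is a nontrivial element of $\Lambda$, and Lemma
\ref{kernel} applies. Any other irrational surface has a unique minimal model
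$X$, and its birational maps are automorphisms of $X$. Those acting trivially
on the lattice of numerical classes of divisors form an algebraic group. Its
identity component is an abelian variety, since $X$ is not ruled. So the action
of $\Gamma$ on this lattice has image which is not virtually solvable, and
Theorem \ref{linear} applies. \qed

{\bf Proof of Theorem \ref{ueg}.}
Uniform exponential growth passes to a group from a quotient and from a
subgroup of finite index. A finitely generated virtually solvable group is
virtually nilpotent or has uniform exponential growth, by the Milnor--Wolf
theorem and \cite{Os}. So assume that $\Gamma$ is not virtually solvable.

Suppose that $\Gamma$ is not conjugate into $\cal J$. The preceding proof then
uses characteristic zero only through Lemma \ref{pingpong}. Using Lemma
\ref{bf}, 2) instead, we get two generators of a free semigroup whose length is
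bounded by an absolute constant. This gives the absolute bound for the entropy.

Finally let $\Gamma\le\cal J$. If $B$ is not virtually nilpotent, it has
uniform exponential growth by Theorem \ref{linear} or by \cite{Os}, and so has
$\Gamma$. Otherwise $B$ is virtually abelian, as it lies in $\PGL_2(k)$, and we
may assume that it is abelian. Then $\Lambda$ is not virtually solvable, and
$S^4\cap\Lambda\ne\{1\}$ for every generating set $S$. By Lemma \ref{kernel},
$\Gamma$ has the UFG-property. \qed

\begin{thebibliography}{99}

\bibitem{AN} R. C. Alperin, G. A. Noskov, Nonvanishing of algebraic entropy for
geometrically finite groups of isometries of Hadamard manifolds,
arXiv:math/0408160.

\bibitem{BCG} G. Besson, G. Courtois, S. Gallot, Uniform growth of groups
acting on Cartan--Hadamard spaces, {\it J. Eur. Math. Soc.} 13 (2011).

\bibitem{Bl} J. Blanc, Sous-groupes alg\'ebriques du groupe de Cremona,
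{\it Transform. Groups} 14 (2009).

\bibitem{BC} J. Blanc, S. Cantat, Dynamical degrees of birational
transformations of projective surfaces, {\it J. Amer. Math. Soc.} 29 (2016).

\bibitem{BlF} J. Blanc, J.-P. Furter, Topologies and structures of the Cremona
groups, {\it Ann. of Math.} 178 (2013).

\bibitem{BS} A. Borel, J.-P. Serre, Th\'eor\`emes de finitude en cohomologie
galoisienne, {\it Comment. Math. Helv.} 39 (1964).

\bibitem{Br1} E. Breuillard, A strong Tits alternative, arXiv:0804.1395.

\bibitem{Br2} E. Breuillard, A height gap theorem for finite subsets of
$\GL_d(\overline{\mathbb Q})$ and nonamenable subgroups, {\it Ann. of Math.}
174 (2011).

\bibitem{BF} E. Breuillard, K. Fujiwara, On the joint spectral radius for
isometries of non-positively curved spaces and uniform growth,
{\it Ann. Inst. Fourier} 71 (2021).

\bibitem{Ca} S. Cantat, Sur les groupes de transformations birationnelles des
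surfaces, {\it Ann. of Math.} 174 (2011).

\bibitem{CX} S. Cantat, J. Xie, On degrees of birational mappings,
{\it Math. Res. Lett.} 27 (2020).

\bibitem{Co} Y. Cornulier, Nonlinearity of some subgroups of the planar Cremona
group, preprint (2017).

\bibitem{EMO} A. Eskin, S. Mozes, H. Oh, On uniform exponential growth for
linear groups, {\it Invent. Math.} 160 (2005).

\bibitem{Is} V. A. Iskovskikh, Minimal models of rational surfaces over
arbitrary fields, {\it Izv. Akad. Nauk SSSR Ser. Mat.} 43 (1979).

\bibitem{Ko} M. Koubi, Croissance uniforme dans les groupes hyperboliques,
{\it Ann. Inst. Fourier} 48 (1998).

\bibitem{La} S. Lamy, L'alternative de Tits pour $\Aut[{\mathbb C}^2]$,
{\it J. Algebra} 239 (2001).

\bibitem{Lo} A. Lonjou, Pavage de Vorono\"{\i} associ\'e au groupe de Cremona,
{\it Publ. Mat.} 63 (2019).

\bibitem{LPU} A. Lonjou, P. Przytycki, C. Urech, Finitely generated subgroups
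of algebraic elements of plane Cremona groups are bounded,
{\it J. \'Ec. polytech. Math.} 11 (2024).

\bibitem{Ma} J. Mangahas, Uniform uniform exponential growth of subgroups of
the mapping class group, {\it Geom. Funct. Anal.} 19 (2010).

\bibitem{Os} D. Osin, The entropy of solvable groups,
{\it Ergodic Theory Dynam. Systems} 23 (2003).

\bibitem{SS} R. Sauer, E. Schesler, Non-uniform exponential growth and the
decay of growth rates in growing dimensions, arXiv:2605.30163.

\bibitem{SZ} J. Schneider, S. Zimmermann, Algebraic subgroups of the plane
Cremona group over a perfect field, {\it \'Epijournal G\'eom. Alg\'ebrique} 5
(2021).

\bibitem{Se} J.-P. Serre, A Minkowski-style bound for the orders of the finite
subgroups of the Cremona group of rank 2 over an arbitrary field,
{\it Mosc. Math. J.} 9 (2009).

\bibitem{SW} P. Shalen, P. Wagreich, Growth rates, $\Z_p$-homology, and volumes
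of hyperbolic 3-manifolds, {\it Trans. Amer. Math. Soc.} 331 (1992).

\bibitem{Ur} C. Urech, Subgroups of elliptic elements of the Cremona group,
{\it J. Reine Angew. Math.} 770 (2021).

\bibitem{Xi} J. Xie, Periodic points of birational transformations on
projective surfaces, {\it Duke Math. J.} 164 (2015).

\end{thebibliography}
\end{document}
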